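\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=15.6cm,height=23.4cm,centering]{geometry}
\usepackage{booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hW}{\widehat W}

\title{Slow Spots, Parabolic Orbits, and Ergodicity\\
of Smooth Potentials on Intervals of Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smooth potentials whose Newtonian flow is ergodic at one specially chosen
energy were constructed by Donnay and Liverani in 1991. One energy surface,
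however, is a null set in phase space. We construct $C^\infty$ potentials
whose flow is ergodic, with a positive Lyapunov exponent, at every energy in
an interval.

The Jacobi metric of our potentials has nonpositive curvature away from
finitely many soft walls, and a parabolic periodic orbit runs along each
wall. Such an orbit normally bifurcates when the energy changes. We cancel
the bifurcation to first order by slowing the particle near suitable points
of the wall, and then exactly by solving an inverse problem for the
potential. A weighted quadratic form shows that the wall preserves diverging
beams as long as the orbit stays parabolic.

For every compact interval of positive energies, this gives a smooth
scatterer of arbitrarily short range such that every configuration of
disjoint copies on a flat two-torus is ergodic throughout the interval. It
also gives smooth potential wells in the plane that satisfy the ergodic
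hypothesis on an open subset of phase space.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Let $V$ be a $C^\infty$ function on the Euclidean plane or on a flat
two-torus. We consider Newton's equation
\begin{equation}\label{eq:newton}
 z''=-\nabla V(z),
\end{equation}
with energy and energy surfaces
\[
 H(z,v)=\tfrac12|v|^2+V(z),\qquad \Sigma_E=\{H=E\}.
\]
We call $\Sigma_E$ \emph{ergodic and hyperbolic} if it is a compact regular
level, the flow on it is ergodic for the Liouville measure, and almost every
orbit has a positive Lyapunov exponent. By Pesin's formula the metric
entropy is then positive.

Ergodicity of one surface $\Sigma_E$ says nothing about an initial condition
chosen at random with a density. For that purpose a set of energies of
positive measure is needed. The distinction disappears for billiards and
geodesic flows, where a change of energy only rescales time. For
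\eqref{eq:newton} it changes the shape of the orbits. The problem treated
here is whether a smooth potential can be ergodic on a whole interval of
energies.

Following Sinai's theorem on dispersing billiards \cite{Sinai}, ergodicity
was proved for many potentials that have a singular centre or are not smooth
at the edge of their support \cite{Kubo,Knauf,DL,BT}. Some of these results,
such as Knauf's for Coulomb singularities, cover intervals of energies.
Smoothing, on the other hand, tends to create elliptic islands
\cite{D96,D99,TR}; the introduction of \cite{RT} reviews this phenomenon.
The closest earlier work is that of Donnay and Liverani \cite{DL}, whose
ergodic central potentials on the torus include some that are smooth
everywhere. Like the caps in the geodesic flows of \cite{D88,BG2}, these
examples depend on a degenerate closed orbit, and this fixes the energy.
Recent work gives positive entropy for the standard map \cite{OA}, and
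positive entropy and even the Bernoulli property for positively curved
spheres \cite{S1,S2}. It does not address ergodicity of one potential at
varying energies. To our knowledge, no smooth potential on the plane or on a
flat two-torus was known to be ergodic on an interval of energies.

\begin{theorem}[Smooth scatterers]\label{thm:torus}
Let $0<E_-<E_+<\infty$ and $R>0$. There is an even function
$V_{\rm sc}\in C^\infty(\R^2)$, supported in the open disc of radius $R$,
with the following property. On any flat two-torus, take a finite nonempty
family of disjoint embedded discs of radius $R$. Place a congruent copy of
$V_{\rm sc}$ in each disc, and let $V$ be the sum of the copies. Then
$\Sigma_E$ is ergodic and hyperbolic for every $E\in[E_-,E_+]$.
\end{theorem}

The restriction $E_+<\infty$ is necessary. At high energy, a smooth
potential on the torus is a small perturbation of free motion, and KAM tori
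divide the energy surface.

\begin{theorem}[Smooth wells]\label{thm:well}
Let $D\subset\R^2$ be a bounded domain whose boundary consists of $n\ge3$
disjoint real-analytic Jordan curves, none of them convex. Let $D'$ be a
neighbourhood of $\overline D$. There exist $E_1>0$ and
$V\in C^\infty(\R^2)$, with $V\to+\infty$ at infinity, such that for every
$E\in[0,E_1]$ the surface $\Sigma_E$ is ergodic and hyperbolic, and
$D\subset\{V\le E\}\subset D'$.
\end{theorem}

The difficulty is already visible for a central potential. A circular orbit
is a critical point of $r\mapsto r^2(E-V(r))$, and it is degenerate when the
second derivative vanishes too. If this happened along a curve $r(E)$,
differentiating the critical point equation in $E$ would give $2r=0$. We
therefore have to give up the symmetry, and with it the integrability of the
motion near the scatterer. Two tasks result. We must keep a closed orbit
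degenerate at all energies of an interval by a single choice of $V$, and we
must show that this degeneracy can replace integrability.

\subsection*{Plan of the proof}
Four parameters are chosen, in the following order.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}lp{6.1cm}p{6.3cm}@{}}
\toprule
Parameter & Meaning & Purpose\\
\midrule
$d$ & Thickness of the wall & Attaches it to negative curvature\\
$\delta$ & Width of a correction in the wall & Makes the correction $C^3$ small\\
$E_1$ & Length of the energy interval & Keeps the wall close to its model\\
$e_0$ & Lowest kinetic energy in free flight & Makes $E_+/E_-$ large\\
\bottomrule
\end{tabular}
\end{center}
Section~\ref{sec:jacobi} recalls the cone criterion for ergodicity.
Section~\ref{sec:balanced} constructs negatively curved metrics satisfying
one integral condition on each boundary curve. Section~\ref{sec:orbit} uses
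that condition to produce the degenerate orbits.
Sections~\ref{sec:model} and~\ref{sec:persistence} analyse the wall, and
Section~\ref{sec:assembly} assembles the potential. Three consequences are
given in Section~\ref{sec:consequences}.

We identify $\R^2$ with $\mathbb C$. The letters $c$ and $C$ denote positive
constants that may change from line to line.

\section{The Jacobi metric and invariant cones}\label{sec:jacobi}

\subsection{Curvature and diverging variations}
In the region $V<E$, the orbits on $\Sigma_E$ are reparametrized geodesics
of the Jacobi metric $2(E-V)|dz|^2$. Its curvature is
\[
 K_E=\frac{(E-V)\Delta V+|\nabla V|^2}{4(E-V)^3}.
\]

\begin{lemma}[Raising the energy]\label{lem:raise}
If $V=-\frac12e^{2u}$ and $\Delta u>0$ at a point, then $K_E<0$ at that
point for every $E\ge0$.
\end{lemma}

\begin{proof}
We have $K_0=-e^{-2u}\Delta u<0$. This forces $\Delta V<0$, so the numerator
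of $K_E$ decreases with $E$.
\end{proof}

By a \emph{variation} we mean a tangent vector to the energy surface modulo
the direction of the flow. The transport of variations along orbits is
unaffected by a change of time. Where $V<E$, a variation is described by the
normal component $J$ of a Jacobi field and its derivative $J'$ in arclength.
We call it \emph{diverging} if $JJ'\ge0$. Since
\begin{equation}\label{eq:JJ}
 (JJ')'=J'^2-K_EJ^2,
\end{equation}
a diverging variation remains so as long as $K_E\le0$.

\subsection{The ergodicity criterion}
We use the following special case of the theorems of Burns and Gerber
\cite{BG1} and Katok \cite{Katok}. The assertion on exponents goes back to
Wojtkowski \cite{W}.

\begin{theorem}[Cone criterion]\label{thm:cones}
Let $\phi^t$ be the Reeb flow of a $C^\infty$ contact form on a closed
three-manifold, and let $U$ be a connected open set. Let $\mathcal Q$ be a
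continuous family of nondegenerate indefinite quadratic forms on the contact
planes over $U$. Suppose that
\[
 \zeta\ne0,\quad \mathcal Q(\zeta)\ge0
 \quad\Longrightarrow\quad \mathcal Q(D\phi^t\zeta)>0
\]
whenever $t>0$ and both base points belong to $U$. Then the restriction of
the flow to $\bigcup_{t\in\R}\phi^t(U)$ is ergodic for the contact volume
and has a positive Lyapunov exponent almost everywhere.
\end{theorem}

\begin{corollary}\label{cor:cones}
Let $\Sigma_E$ be compact and regular, and let $O\subset\{V<E\}$ be a
connected open set on which $K_E<0$. Suppose that every orbit segment with
both ends over $O$ carries diverging variations to diverging variations.
Then the flow is ergodic, with a positive Lyapunov exponent, on the open set
of orbits that pass over $O$.
\end{corollary}

\begin{proof}
On the Newtonian vector field, the form $v\cdot dz-\eps\,d(v\cdot\nabla V)$
takes the value $|v|^2-\eps D^2V(v,v)+\eps|\nabla V|^2$. This is positive on
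$\Sigma_E$ for small $\eps>0$. The differential of the form is the
symplectic form, so it is a contact form on $\Sigma_E$ whose Reeb flow is a
smooth time change of \eqref{eq:newton}. Identify the contact planes with
the spaces of variations, and take $\mathcal Q=JJ'$ over $O$. The strict
inequality follows from \eqref{eq:JJ} on a short final piece of the segment.
Both conclusions of Theorem~\ref{thm:cones} survive a smooth time change.
\end{proof}

\section{Slow spots and balanced boundaries}\label{sec:balanced}

Let $D\subset\mathbb C$ be a domain with compact real-analytic boundary. Let
$\partial_n$ be the outward normal derivative, and let $\kappa$ be the
curvature of $\partial D$, with the sign for which a disc has $\kappa>0$. We
call $u\in C^\infty(\overline D)$ \emph{balanced} if
\begin{enumerate}[label=(B\arabic*)]
\item $\Delta u>0$ on $\overline D$, and $u$ extends real-analytically
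      across $\partial D$;
\item $\partial_nu=-\kappa$ on $\partial D$;
\item $\int_\Gamma\kappa e^{-2u}\,|dz|=0$ for each component $\Gamma$ of
      $\partial D$.
\end{enumerate}
The first two conditions say that $e^{2u}|dz|^2$ has negative curvature and
geodesic boundary. The third will cancel the first-order effect of a change
of energy.

For the potential $-\frac12e^{2u}$ at energy zero, $e^u$ is the speed. A
short arc on which the particle is very slow therefore decides the sign of
the integral in (B3), and moving this slow spot changes the sign. A region
of small speed also serves to magnify a geometric feature in \cite{GG},
where it produces a heteroclinic orbit.

\subsection{Existence of balanced functions}

\begin{lemma}[The exterior of a curve]\label{lem:exterior}
Let $D$ be the exterior of a nonconvex real-analytic Jordan curve that is
symmetric under $z\mapsto-z$. Let $z=F(e^{t+i\theta})$, $t\ge0$, be an odd
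conformal parametrization of $\overline D$. There is an even balanced
function $u$ such that $\partial_tu\to-1/3$, uniformly in $\theta$, as
$t\to\infty$.
\end{lemma}

\begin{proof}
For $0\le r<1$ and $\theta_0\in\R$, define $u$ by
\[
 e^u|dz|=g^{1/3}\,|dt+i\,d\theta|,\qquad
 g=\cosh2t-r\cos2(\theta-\theta_0).
\]
In the variables $(t,\theta)$ we have $g\Delta g-|\nabla g|^2=4(1-r^2)>0$,
and $F$ extends conformally across the unit circle. This gives (B1). As $g$
is even in $t$, the boundary is a geodesic, which is (B2). The function $u$
is even in $z$, and $\partial_tu\to\frac23-1$.

The integral in (B3) equals
\[
 \int_0^{2\pi}\frac{\kappa\,|F'(e^{i\theta})|^3\,d\theta}
 {(1-r\cos2(\theta-\theta_0))^{2/3}}.
\]
The function $|\theta|^{-4/3}$ is not integrable at zero, and
$\kappa(\theta_0+\pi)=\kappa(\theta_0)$. Hence the integral tends to
$\pm\infty$ as $r\to1$ when $\pm\kappa(\theta_0)>0$. Both signs occur,
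because the curve is not convex. By continuity the integral vanishes for
some $(r,\theta_0)$.
\end{proof}

\begin{lemma}[Bounded domains]\label{lem:bounded}
Every domain $D$ as in Theorem~\ref{thm:well} has a balanced function.
\end{lemma}

\begin{proof}
Since $\int_{\partial D}\kappa\,|dz|=2\pi(2-n)$, there is a solution $u_0$ of
\[
 \Delta u_0=2\pi(n-2)/|D|,\qquad \partial_nu_0=-\kappa.
\]
Let $G(z,\zeta)$ be the Neumann function with zero mean, so that
$\Delta_zG=\delta_\zeta-1/|D|$ and $\partial_nG=0$ for $\zeta\in D$. It is
continuous on $\overline D\times\overline D$ off the diagonal, and
$G(z,\zeta)=\pi^{-1}\log|z-\zeta|+O(1)$ for $\zeta\in\partial D$.

On each boundary component $\Gamma_j$ choose points $\zeta_j^\pm$ with
$\pm\kappa(\zeta_j^\pm)>0$. Let $\nu_j^\pm$ be smooth probability densities
with compact support in $D$, concentrated near these points. For
$t\in[0,1]^n$ set
\[
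 u_t=u_0+\frac{3\pi}5\sum_{j=1}^n\int_D G(\cdot,\zeta)
   \bigl(t_j\nu_j^++(1-t_j)\nu_j^-\bigr)(\zeta)\,d\zeta .
\]
Condition (B2) holds, and $\Delta u_t>0$ because $3\pi n/5<2\pi(n-2)$ for
$n\ge3$. Near the boundary $\Delta u_t$ is constant and the Neumann data are
analytic, so (B1) holds as well.

Suppose $t_j=1$, and let the supports of all the densities shrink to their
respective points. On $\Gamma_j$, the terms with index different from $j$
stay bounded, uniformly in $t$. The $j$th term contributes to $e^{-2u_t}$ a
factor that converges, locally uniformly away from $\zeta_j^+$, to a
function comparable to $|z-\zeta_j^+|^{-6/5}$. By Fatou's lemma on an arc
around $\zeta_j^+$ where $\kappa>0$, the $j$th integral in (B3) tends to
$+\infty$, uniformly on the face $t_j=1$. In the same way it tends to
$-\infty$ on the face $t_j=0$. For small supports, the Poincar\'e--Miranda
theorem gives a common zero of the $n$ integrals.
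\end{proof}

\subsection{Coordinates along the boundary}\label{sec:coordinates}
Let $u$ be balanced and let $\Gamma$ be a component of $\partial D$.
Parametrize $\Gamma$ as $z(iy)$, $y\in\R/\ell\Z$, by arclength for
$e^{2u}|dz|^2$, with $D$ on the left. By analyticity, this extends to a
conformal embedding $z(w)$, $w=x+iy$, of a thin strip around $x=0$, in which
$D$ is the side $x<0$. Put
\[
 m=|z'(w)|^2,\qquad \hat u=u+\tfrac12\log m .
\]
We write $\av{\cdot}$ for the mean in $y$ on the circle $x=0$.

On this circle $m=e^{-2u}$ and $m_x=2\kappa m^{3/2}$. Conditions (B1) and
(B2) therefore give
\begin{equation}\label{eq:hatu}
 \Delta\hat u>0,\qquad \hat u(0,y)=\hat u_x(0,y)=0,\qquad
 \hat u_{xx}(0,y)>0 .
\end{equation}
Moreover
\begin{equation}\label{eq:m}
 \av{m_x}=0,\qquad m_x(0,\cdot)\not\equiv0,\qquad \av{m_{xx}}>0 .
\end{equation}
The first relation is (B3). The second holds because $\Gamma$ is not
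straight. The third follows from $\Delta m=4|z''|^2$, since the nonconstant
periodic function $z(w)$ is not affine.

In these coordinates, and in the time $d\tau=dt/m$, the motion on $\Sigma_E$
becomes
\begin{equation}\label{eq:strip}
 \dot x=p,\quad \dot y=q,\quad \dot p=W_x,\quad \dot q=W_y,
 \qquad p^2+q^2=2W,
\end{equation}
with $W=m(E-V)$. The Jacobi metric is $2W|dw|^2$, and we refer to its
geodesics as \emph{geodesics of $W$}. Raising the energy by $E$ adds $Em$
to $W$.

\section{A degenerate orbit at every nearby energy}\label{sec:orbit}

A graph $x=X(y)$ is a geodesic of $W$ exactly when
\begin{equation}\label{eq:geodesic}
 X_{yy}=(1+X_y^2)\,\frac{W_x-X_yW_y}{2W}.
\end{equation}
We call an $\ell$-periodic solution \emph{degenerate}, or parabolic, if its
linearized equation $\xi''=A\xi+B\xi'$ has a nonzero $\ell$-periodic
solution. Equivalently, $\mathcal D:=\det(\mathcal M-\mathrm{Id})$ vanishes,
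where $\mathcal M$ is the monodromy matrix. For $A=B=0$ this matrix is
$\left(\begin{smallmatrix}1&\ell\\0&1\end{smallmatrix}\right)$. Computing
its lower left entry to first order, we find, for small $A$ and $B$,
\begin{equation}\label{eq:discriminant}
 \mathcal D=-\ell\int_0^\ell A\,dy+O\bigl(\|A\|_\infty^2+\|B\|_\infty^2\bigr).
\end{equation}

\begin{proposition}[Persistent degeneracy]\label{prop:orbit}
Let $m$ be smooth near $x=0$, $\ell$-periodic in $y$, and satisfy
\eqref{eq:m}. There exist $\lambda>0$ and smooth functions $W^\sharp(x,y)$
and $X(y,E)$, $\ell$-periodic in $y$ and defined for small $|x|$ and $|E|$,
such that
\[
 W^\sharp=\tfrac12-\tfrac\lambda3x^3+O(x^4),\qquad X(y,0)=0,
\]
and $X(\cdot,E)$ is a degenerate closed geodesic of $W^\sharp+Em$ for every
small $|E|$.
\end{proposition}

The proof occupies the rest of this section. We write
$W_*=\frac12-\frac\lambda3x^3$. All remainders $O(E^j)$ and $O(x^j)$ below
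are smooth functions, so they may be differentiated.

\subsection{The choice of the cubic coefficient}
For $W=W_*+Em$, the right-hand side of \eqref{eq:geodesic} is
\[
 Em_x+EXm_{xx}-EX_ym_y-2E^2mm_x-\lambda X^2
\]
up to terms of third order in $(X,X_y,E)$. Here $m$ and its derivatives are
evaluated at $x=0$. Thus $X^{\rm app}=EN+E^2N_2$ solves the equation up to
$O(E^3)$ if
\[
 N''=m_x,\qquad N_2''=m_{xx}N-m_yN'-2mm_x-\lambda N^2 .
\]
By \eqref{eq:m}, the first equation has a periodic solution
$N_0\not\equiv0$ with zero mean. We take
\[
 N=N_0+\frac{\av{m_{xx}}}{2\lambda}.
\]
Since $\av{m_yN'}=-\av{mm_x}$, the second equation has a periodic solution
if and only if
\[
 \frac{\av{m_{xx}}^2}{4\lambda}-\lambda\av{N_0^2}
 +\av{m_{xx}N_0-mm_x}=0 .
\]
The left-hand side decreases from $+\infty$ to $-\infty$ on $(0,\infty)$,
and we let $\lambda$ be its zero. Along $X^{\rm app}$ the linearized
equation has $A=E(m_{xx}-2\lambda N)+O(E^2)$ and $B=O(E)$. By
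\eqref{eq:discriminant} and the choice of the mean of $N$,
\begin{equation}\label{eq:approxD}
 \mathcal D=O(E^2).
\end{equation}

\subsection{Recovering the potential from the orbits}
We now prescribe the curves and solve for the potential. This is the
classical inverse problem of dynamics, and \eqref{eq:transport} below is a
form of Szebehely's equation \cite{Sz}.

There is a short closed interval $I=[y_0,y_1]$ on which neither $N$ nor
$(1/N)''$ vanishes. Indeed, otherwise $1/N$ would be affine on each
component of $\{N\ne0\}$, which is impossible for a nonconstant smooth
periodic function $N$. Fix a smooth $\varphi\ge0$, not identically zero,
supported in the interior of $I$, and extend it periodically. Then
\begin{equation}\label{eq:nonzero}
 \int_I\frac{\varphi''}N\,dy=\int_I\varphi\,\Bigl(\frac1N\Bigr)''dy\ne0 .
\end{equation}

Let $Z(y,E)$, $y\in[y_0,y_1+\ell]$, be the geodesic of $W_*+Em$ with the
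Cauchy data of $X^{\rm app}$ at $y_0$. It equals $X^{\rm app}+O(E^3)$. Using
a cutoff in the interior of $I$ to pass from $Z(y+\ell,E)$ to $Z(y,E)$, we
obtain a periodic function $X^0=X^{\rm app}+O(E^3)$. It is a geodesic of
$W_*+Em$ outside a fixed compact subset of the interior of $I$. We look for
\[
 X(y,E)=X^0(y,E)+\psi(E)\varphi(y)
\]
with $\psi$ in the complete metric space
\[
 \mathcal B=\{\psi\in C^1[-e,e]:\ \psi(0)=0,\ \|\psi'\|_\infty\le b\},
\]
where the distance is $\|\psi_1'-\psi_2'\|_\infty$. For small $b$ and $e$ we
have $X_E\ne0$ on $I$. The curves $X(\cdot,E)$ then foliate a neighbourhood
of $x=0$ in $\R\times I$.

Suppose for a moment that $W^\sharp$ is given. Put $\hW=W^\sharp+Em$ and
$\omega(y,E)=\hW(X(y,E),y)$. Spatial derivatives of $\hW$ are taken at fixed
$E$. The chain rule gives
\begin{equation}\label{eq:chain}
 \omega_y=\hW_y+X_y\hW_x,\qquad \omega_E=X_E\hW_x+m .
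\end{equation}
By the first identity, \eqref{eq:geodesic} is equivalent to $\hW_x=T$, where
\[
 T:=\frac{2X_{yy}\,\omega}{(1+X_y^2)^2}+\frac{X_y\,\omega_y}{1+X_y^2}.
\]
The geodesic equation therefore implies
\begin{equation}\label{eq:transport}
 \omega_E=X_E\,T+m(X,y),
\end{equation}
and the converse holds wherever $X_E\ne0$.

We now reverse this computation. For $\psi\in\mathcal B$, let $\omega[\psi]$
be the solution of \eqref{eq:transport} on $(\R/\ell\Z)\times[-e,e]$ with
$\omega(y,0)=\frac12$. This is a linear transport equation whose
coefficients are smooth functions of $(y,E,\psi,\psi')$. Integration along
characteristics shows that the solution is smooth in $y$ and that, for each
$|E|\le e$,
\begin{equation}\label{eq:lipschitz}
 \|\omega[\psi]-\tfrac12\|_{C^3_y}\le Ce,\qquad
 \|\omega[\psi_1]-\omega[\psi_2]\|_{C^2_y}
 \le Ce\,\|\psi_1'-\psi_2'\|_\infty .
\end{equation}
For the second bound, the difference solves a transport equation with zero
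initial value. By the first bound, its source is at most
$C\|\psi_1'-\psi_2'\|_\infty$ in $C^2_y$.

When $\psi$ is smooth, define $W[\psi]$ near $x=0$ by
\[
 W[\psi](X,y)=\omega[\psi]-E\,m(X,y)\quad\text{for }y\in I,
 \qquad W[\psi]=W_*\quad\text{for }y\notin I .
\]

\begin{lemma}[Exact closed orbits]\label{lem:inverse}
Let $e$ be small and let $\psi\in\mathcal B$ be smooth. Then $W[\psi]$ is
smooth, and each $X(\cdot,E)$ is a closed geodesic of $W[\psi]+Em$. If
$\psi=O(E^3)$, then $W[\psi]-W_*=O(x^4)$.
\end{lemma}

\begin{proof}
Let $\omega_*=(W_*+Em)(X,y)$, so that $\omega_*(y,0)=\frac12$. Outside a
compact subset of the interior of $I$, the curves are geodesics of $W_*+Em$,
and $\omega_*$ solves \eqref{eq:transport}. By uniqueness along
characteristics, $\omega[\psi]=\omega_*$ near the ends of $I$ when $e$ is
small. Hence the two definitions of $W[\psi]$ agree there. On $I$, the
geodesic equation follows from \eqref{eq:transport}, since $X_E\ne0$.

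If $\psi=O(E^3)$, then $X=X^{\rm app}+O(E^3)$, and $\omega_*$ solves
\eqref{eq:transport} everywhere up to $O(E^3)$. Thus
$\omega[\psi]-\omega_*=O(E^4)$. On $I$, $|X|$ is comparable to $|E|$.
\end{proof}

\subsection{A contraction for the degeneracy condition}
The coefficients $A,B$ depend on $\hW$ only through the following values
along the curve, which for $y\in I$ are
\[
 \hW=\omega,\quad \hW_x=T,\quad \hW_y=\omega_y-X_yT,\quad
 \hW_{xx}=\frac{T_E-m_x}{X_E},\quad \hW_{xy}=T_y-X_y\hW_{xx}.
\]
In $T_E$ we eliminate $\omega_E$ and $\omega_{yE}$ by means of
\eqref{eq:transport}. On $I$, the coefficients then become smooth functions
of $(y,E,\psi,\psi',\omega,\omega_y,\omega_{yy})$. Outside $I$ they are
fixed smooth functions of $(y,E)$. Consequently
\[
 \mathcal D=\mathcal D\bigl(E,\psi(E),\psi'(E),\omega(\cdot,E)\bigr),
\]
where the right-hand side is a smooth function near $(0,0,0,\frac12)$ in
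$\R^3\times C^2(I)$.

At a point $(0,0,\psi',\frac12)$ we have $X=T=0$, $X_E=N+\psi'\varphi$ and
$T_E=N''+\psi'\varphi''$. Thus $B=0$, while
$A=\psi'\varphi''/(N+\psi'\varphi)$ on $I$ and $A=0$ elsewhere. By
\eqref{eq:discriminant} and \eqref{eq:nonzero}, at $(0,0,0,\frac12)$,
\[
 \mathcal D=0,\qquad
 \partial_{\psi'}\mathcal D=-\ell\int_I\frac{\varphi''}N\,dy\ne0 .
\]
The implicit function theorem turns $\mathcal D=0$ into
\begin{equation}\label{eq:volterra}
 \psi'(E)=\Lambda\bigl(E,\psi(E),\omega[\psi](\cdot,E)\bigr),
\end{equation}
with $\Lambda$ smooth and $\Lambda(0,0,\frac12)=0$. By \eqref{eq:lipschitz},
the integral of the right-hand side from $0$ to $E$ defines a map of
$\mathcal B$ into itself with Lipschitz constant at most $\frac12$, for all
small $e$. Let $\psi$ be its fixed point.

If $\psi\in C^j$, then \eqref{eq:transport} shows that
$E\mapsto\omega[\psi](\cdot,E)$ is of class $C^j$ with values in every space
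$C^i_y$. Equation \eqref{eq:volterra} then gives $\psi\in C^{j+1}$. Hence
$\psi$ is smooth.

It remains to show that $\psi=O(E^3)$. By Lemma~\ref{lem:inverse},
$W[0]-W_*=O(x^4)$. The coefficients $A,B$ for $W[0]+Em$ along $X^0$
therefore differ by $O(E^2)$ from those used in \eqref{eq:approxD}. It
follows that $\mathcal D(E,0,0,\omega[0])=O(E^2)$, and hence that
$\Lambda(E,0,\omega[0])=O(E^2)$. The contraction thus moves the zero
function by at most $Ce^2$, so $\|\psi'\|_\infty\le2Ce^2$. The constant is
independent of $e$, and the restriction of $\psi$ to a smaller interval is
the fixed point for that interval. Therefore $\psi'=O(E^2)$.
Proposition~\ref{prop:orbit} follows, with $W^\sharp=W[\psi]$.

\section{The model wall}\label{sec:model}

Fix $\lambda,a,d>0$ with $\lambda a^3\le3/8$. Let $s$ be a smooth convex
function on $\R$ such that $s(x)=x$ for $x\le d/2$ and
$\lambda s(d)^3\ge3$. On the strip $S=[-2a,d]\times\R/\ell\Z$ set
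\begin{equation}\label{eq:model}
 f=\tfrac\lambda3s^3,\qquad W_*=\tfrac12-f(x).
\end{equation}
Near $x=0$ this is the function $W_*$ of Section~\ref{sec:orbit}. Since
$W_*(d)<0$, no orbit reaches $x=d$. For $x<0$,
\begin{equation}\label{eq:logconvex}
 (\log W_*)''=-\lambda x\,(1+\lambda x^3/3)\,W_*^{-2},
\end{equation}
so the curvature is negative where $-3<\lambda x^3<0$.

In this section we consider \eqref{eq:strip} with $W=W_*$, on the compact
part $x\ge-a$ of the energy surface. The quantities $q$ and
$h=\frac12p^2+f$ are conserved, and
\[
 2h+q^2=1,\qquad q^2\le\tfrac54 .
\]
The circle $x=0$ carries the two closed orbits
$\gamma^\pm=\{x=p=0,\ q=\pm1\}$. Our aim is a quadratic form on variations
that increases strictly away from $\gamma^\pm$, that is, a Lyapunov form in
the sense of \cite{Lew,Katok}. Its rate of increase near $\gamma^\pm$ must
be known precisely.

\subsection{An explicit monotone form}
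Write a variation as $\zeta=(\delta x,\delta y,\delta p,\delta q)$, with
\[
 \delta h=p\,\delta p+f'\delta x=-q\,\delta q .
\]
The component $\delta q$ is constant along the flow. Put
\[
 k=\frac{2s}{3s'},\qquad
 \Theta=2h\,\delta y+q\,(k\,\delta p-p\,\delta x).
\]
Then $kf'=2f$ and $k'=\frac23(1-ss''/s'^2)\le\frac23$. The linear form
$\Theta$ vanishes on the flow direction $(p,q,-f',0)$, so it is defined on
variations. From $kf''=(2-k')f'$ we obtain
$\frac d{d\tau}(k\,\delta p-p\,\delta x)=(k'-1)\,\delta h$, and hence
\[
 \dot\Theta=(1-k'q^2)\,\delta q .
\]
Since $k'q^2\le5/6$, for small $\eps_1>0$ the form
$Q_0=\delta q\,(\Theta+\eps_1p\,\delta q)$ satisfies
\begin{equation}\label{eq:Q0}
 \dot Q_0=(1-k'q^2-\eps_1f')\,\delta q^2\ge\tfrac1{12}\,\delta q^2 .
\end{equation}

\begin{lemma}[Entrance and exit]\label{lem:entrance}
At $x=-a$, every nonzero variation satisfies
\begin{equation}\label{eq:entrance}
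 p>0,\ JJ'\ge0\ \Longrightarrow\ Q_0>0,
 \qquad
 p<0,\ JJ'\le0\ \Longrightarrow\ Q_0<0 .
\end{equation}
\end{lemma}

\begin{proof}
The normal component is $J=p\,\delta y-q\,\delta x$, and $JJ'$ has the sign
of $J\dot J$. Let $p>0$, and choose the representative with $\delta x=0$.
Then $\delta p=-q\,\delta q/p$ and
\[
 J\dot J=2W_*\,\delta y\,\delta q-f'p\,\delta y^2 .
\]
If this is nonnegative and $\zeta\ne0$, then $\delta q\ne0$ and
$t=\delta y/\delta q$ lies in $[0,2W_*/(f'p)]$. The ratio
$\Theta/\delta q=2ht-kq^2/p$ is affine in $t$. It is nonnegative at $t=0$,
because $k(-a)<0$. At the other endpoint it equals
\[
 \frac{(p^2+2f)(p^2+q^2)-2fq^2}{f'p}=\frac p{f'}>0 .
\]
Thus $Q_0\ge\eps_1p\,\delta q^2>0$. The reversal $(p,q)\mapsto(-p,-q)$
changes the signs of $Q_0$ and of $J\dot J$, which gives the second
implication.
\end{proof}

\subsection{Weights near the closed orbits}
The function $\rho=(s^6+p^4)^{1/12}$ vanishes only on $\gamma^\pm$. Near
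these orbits we use $\pm y$ as time and represent variations by
$(\delta x,\delta p)$, with $\delta y=0$. Off $\gamma^\pm$, fix a smooth
Euclidean norm on variations which near $\gamma^\pm$ is
\[
 \|\zeta\|^2=\rho^{-4}\delta x^2+\rho^{-6}\delta p^2 .
\]
A function of $(x,p)$ has \emph{order $j$} if it is $O(\rho^j)$ and its
derivatives in $x$ and $p$ are $O(\rho^{j-2})$ and $O(\rho^{j-3})$. A
quadratic form has order $j$ if its coefficients of $\delta x^2$,
$\delta x\,\delta p$ and $\delta p^2$ have orders $j-4$, $j-5$ and $j-6$.

Suppose that a vector field $(Y^1,Y^2)$ in the $(x,p)$ plane, possibly
depending on $y$, satisfies
\begin{equation}\label{eq:weights}
 \frac{|Y^1|}{\rho^3}+\frac{|Y^2|}{\rho^4}+|Y^1_p|
 +\frac{|Y^1_x|+|Y^2_p|}\rho+\frac{|Y^2_x|}{\rho^2}\le\mu .
\end{equation}
Comparing powers of $\rho$ term by term, we see that the derivative along
this field of a function of order $j$ is at most $C\mu\rho^{j+1}$ in
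absolute value. Likewise, the Lie derivative of a form of order $j$ is at
most $C\mu\rho^{j+1}\|\zeta\|^2$. The model field $(p,-\lambda x^2)/|q|$
satisfies \eqref{eq:weights} for some finite $\mu$.

\begin{lemma}[Strict monotonicity]\label{lem:strict}
Let $p_0>0$. Off $\gamma^\pm$ there exist a $C^1$ function $L$ of order $13$
and a $C^1$ quadratic form $Q$ of order $11$ such that
\begin{equation}\label{eq:strict}
 \dot L\ge c\rho^{14},\qquad \dot Q(\zeta)\ge c\rho^{12}\|\zeta\|^2,
\end{equation}
and such that \eqref{eq:entrance} holds for $Q$ wherever $|p|\ge p_0$.
\end{lemma}

\begin{proof}
In the variables $(s,p)$ the motion follows the field
$p\,\partial_s-\lambda s^2\partial_p$, multiplied by $s'\ge1$. Set
\[
 L=-p|p|^{10/3}+\eps_2\bigl(sp|p|^{8/3}-p|s|^5\bigr).
\]
Along this field, the first term has derivative
$\frac{13}3\lambda s^2|p|^{10/3}$, which is positive off the two axes. The
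bracket has derivative $|p|^{14/3}$ on $s=0$ and $\lambda|s|^7$ on $p=0$.
For small $\eps_2>0$, the derivative of $L$ is therefore positive on the
compact curve $s^6+p^4=1$. Homogeneity under $(s,p)\mapsto(r^2s,r^3p)$ gives
the first inequality.

Off $\gamma^\pm$, the linear form $\delta q$ is nonzero. Its kernel is
spanned by the variation $\partial_y$, which is invariant under the flow.
Near $\gamma^\pm$ we have $\delta q=-(\lambda x^2\delta x+p\,\delta p)/q$,
and $\partial_y$ is represented by $(-p,\lambda x^2)/q$. Thus the dual norm
of $\delta q$ is comparable to $\rho^6$, and $\|\partial_y\|$ is comparable
to $\rho$. Define
\[
 Q_1(\zeta)=L\,\frac{\|\zeta\|^2}{\|\partial_y\|^2}.
\]
Both $Q_0$ and $Q_1$ have order $11$. In particular
$|\dot Q_1(\zeta)|\le C\rho^{12}\|\zeta\|^2$, while
$\dot Q_1(\partial_y)=\dot L\ge c\rho^{12}\|\partial_y\|^2$.

Split $\zeta=\zeta_1+\zeta_2$ orthogonally, with $\zeta_1$ parallel to
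$\partial_y$. These bounds and \eqref{eq:Q0} give
\[
 \dot Q_0(\zeta)\ge c\rho^{12}\|\zeta_2\|^2,\qquad
 \dot Q_1(\zeta)\ge\rho^{12}\bigl(c\|\zeta_1\|^2-C\|\zeta_2\|^2\bigr).
\]
Hence $Q=Q_0+\eps_3Q_1$ satisfies \eqref{eq:strict} for small $\eps_3>0$.
For unit variations with $|p|\ge p_0$, the conclusions of
\eqref{eq:entrance} are strict inequalities on compact sets. They persist
when $\eps_3$ is small.
\end{proof}

\section{Persistence of the cone condition}\label{sec:persistence}

Burns and Gerber \cite{BG2} showed that a cap keeps its invariant cones
under perturbations that preserve the two-jet of the metric along its
boundary geodesic. The next statement is of the same kind. It requires only
that a nearby closed geodesic be degenerate, which is what
Proposition~\ref{prop:orbit} provides.

\begin{proposition}[Perturbed walls]\label{prop:wall}
For the model \eqref{eq:model} there is $\eps_0>0$ with the following
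property. Let $W\in C^\infty(S)$ satisfy $\|W-W_*\|_{C^3}<\eps_0$, and
suppose that $W$ has a degenerate closed geodesic $x=X(y)$ with
$\|X\|_{C^1}<\eps_0$. Then, for the system \eqref{eq:strip}:
\begin{enumerate}[label=(\roman*)]
\item every orbit segment in $\{x\ge-a\}$ with both ends on $\{x=-a\}$
      carries diverging variations to diverging variations;
\item the orbits that stay in $\{x\ge-a\}$ for all time form a null set.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, $o(\cdot)$ refers to $\eps_0\to0$ and is uniform in $W$ and
$X$.

\emph{Shallow passages.}
For small $\eps_0$, on $-a\le x\le-a/2$ the curvature is negative by
\eqref{eq:logconvex}, and $\ddot x=W_x\le-\lambda a^2/8$. Set
$p_0^2=\lambda a^3/8$. A segment as in (i) with $|p|<p_0$ at one of its ends
cannot reach $x=-a/2$. For such a segment, (i) follows from \eqref{eq:JJ}.
Fix $L$ and $Q$ from Lemma~\ref{lem:strict} for this $p_0$. We transfer them
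to the perturbed system.

\emph{Normal coordinates.}
Near $\gamma^+$, with $y$ as time, the motion in the $(x,p)$ plane has the
Hamiltonian $\mathcal H=-\sqrt{2W-p^2}$. On a fixed neighbourhood of the
origin, it is $C^3$ close to the model Hamiltonian $\mathcal H_*$. The
closed geodesic gives a periodic solution $(X,P)$ that is $o(1)$ in $C^1$.
The coefficient matrix of the linearization along this solution is
$\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)+o(1)$. The
limiting monodromy has only one eigendirection. Hence the periodic solution
$(\xi,\eta)$ of the linearized system, which exists by assumption, can be
normalized to be $(1,0)+o(1)$ in $C^1$.

Make the periodic symplectic change of variables
\begin{equation}\label{eq:normal}
 x=X+\xi\tilde x,\qquad p=P+\eta\tilde x+\tilde p/\xi .
\end{equation}
The new Hamiltonian $\widetilde{\mathcal H}$ is the composition of
$\mathcal H$ with this affine map, plus a polynomial of degree at most two
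in $(\tilde x,\tilde p)$ with no $\tilde p^2$ term. The origin is now a
solution, and the constant vector $(1,0)$ solves the linearized system. Up
to an irrelevant function of $y$, the second-order Taylor polynomial of
$\widetilde{\mathcal H}$ is therefore $\frac12\sigma(y)\tilde p^2$, where
$\sigma=\mathcal H_{pp}/\xi^2=1+o(1)$. The third derivatives of
$\widetilde{\mathcal H}$ in $(\tilde x,\tilde p)$ differ from those of
$\mathcal H_*$ by $o(1)$. Thus
\[
 \widetilde{\mathcal H}
 =\mathcal H_*(\tilde x,\tilde p)+\tfrac12(\sigma-1)\tilde p^2+\mathcal R,
\]
where $\mathcal R$ has zero two-jet at the origin and third derivatives
$o(1)$.

Evaluate $\rho$, $L$, $Q$ and the norm in the new variables. Since
$|\tilde x|+|\tilde p|\le C\rho^2$, the first derivatives of $\mathcal R$
are $o(\rho^4)$ and its second derivatives are $o(\rho^2)$. The difference
between the two Hamiltonian vector fields therefore satisfies
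\eqref{eq:weights} with $\mu=o(1)$. Hence \eqref{eq:strict} remains valid,
with a smaller $c$, on a punctured neighbourhood of the perturbed closed
orbit whose size does not depend on $\eps_0$. The same argument applies near
$\gamma^-$, with $-y$ as time.

\emph{Gluing.}
Identify the perturbed energy surface with the model one by projecting along
a fixed transverse direction field, chosen tangent to $x=-a$. The two vector
fields are then $C^1$ close. Outside small fixed neighbourhoods of
$\gamma^\pm$, keep $L$, and compose $Q$ with the projection along the
perturbed field onto a fixed transverse plane field. Join these objects to
those of the previous step by a fixed partition of unity.

On the compact overlaps both versions converge in $C^1$ to the model
objects, because $X$, $P$, $\xi-1$ and $\eta$ are $o(1)$ in $C^1$. Away from
$\gamma^\pm$, the inequalities \eqref{eq:strict} and \eqref{eq:entrance} are
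strict on compact sets. For small $\eps_0$ we thus obtain a function $L$ and
a form $Q$ that increase strictly off the two perturbed closed orbits, with
$Q$ satisfying \eqref{eq:entrance} for $|p|\ge p_0$.

\emph{Conclusion.}
Consider a segment as in (i) with $|p|\ge p_0$ at both ends. It does not
meet the two closed orbits. A nonzero diverging variation has $Q>0$ at the
entrance, hence also at the exit. The second implication in
\eqref{eq:entrance} gives $JJ'>0$ there. This proves (i).

The set in (ii) is compact and invariant, so almost all of its points are
recurrent. Since $L$ increases strictly, every recurrent point lies on one
of the two closed orbits.
\end{proof}

\section{From the walls to a smooth potential}\label{sec:assembly}

\subsection{Attaching the walls}
Let $u$ be a balanced function on $D$. At each boundary component, introduce
the coordinates of Section~\ref{sec:coordinates} and apply
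Proposition~\ref{prop:orbit}. This determines $\lambda$, $W^\sharp$ and $X$
for that component. For $x\le0$ put
\[
 \beta(x)=\tfrac12\log\bigl(1-\tfrac23\lambda x^3\bigr).
\]
By \eqref{eq:hatu}, $\hat u\ge cx^2$ near $x=0$, whereas $\beta=O(|x|^3)$.
Choose $d$ so small that the strips $|x|\le2d$ are embedded and disjoint,
that $\lambda d^3\le3/8$, and that $\hat u>\beta$ on $x=-d$. Choose
$\vartheta>0$ such that $\hat u-\beta\ge2\vartheta$ on all the circles
$x=-d$.

Let $\Psi$ be a smooth convex function with $\Psi(t)=\max(t,0)$ for
$|t|\ge\vartheta/2$. On $-d\le x\le0$ consider
\[
 \hat u_1=\beta+\Psi(\hat u-\vartheta-\beta).
\]
This function equals $\hat u-\vartheta$ near $x=-d$, and it equals $\beta$
on $-2a\le x\le0$ for some $a\in(0,d/2)$. Since $0\le\Psi'\le1$,
\eqref{eq:hatu} and \eqref{eq:logconvex} give
\[
 \Delta\hat u_1\ge(1-\Psi')\beta''+\Psi'\Delta\hat u>0
 \qquad\text{for }-d\le x<0 .
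\]
Define $u_1=\hat u_1-\frac12\log m$ in these strips, and $u_1=u-\vartheta$
in the rest of $D$. Then $u_1$ is smooth, and $\Delta u_1>0$ in $D$.

For each boundary component, fix a model wall \eqref{eq:model} with these
values of $\lambda,a,d$, and let $\eps_0$ be given by
Proposition~\ref{prop:wall}. Let $\chi\in C_c^\infty(-1,1)$ equal one near
zero, and set
\[
 W_\delta=W_*+\chi(x/\delta)\,(W^\sharp-W_*).
\]
Since $W^\sharp-W_*=O(x^4)$, we have $\|W_\delta-W_*\|_{C^3}=O(\delta)$. Fix
a small $\delta<a$ for which this norm is less than $\eps_0/2$.

Let $O$ be the connected open set obtained from $D$ by removing the strips
$-a\le x<0$. Define
\begin{equation}\label{eq:V}
 V=-\tfrac12e^{2u_1}\quad\text{on }O,\qquad
 V=-W_\delta/m\quad\text{on }-2a\le x\le d .
\end{equation}
The two definitions agree on the overlaps, and $V>0$ on the circles $x=d$.
Extend $V$ smoothly to the rest of the plane, with a positive lower bound
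there. If $D$ is bounded, let $V\to+\infty$ at infinity.

Zero is a regular value of $V$, because $V$ vanishes only where
$f=\frac12$. In the strips, $m(E-V)=W_\delta+Em$. We can therefore choose
$E_1>0$ such that, for every $E\in[0,E_1]$:
\begin{enumerate}[label=(\alph*)]
\item $E$ is a regular value of $V$, and $\{V\le E\}$ is contained in the
      union of $D$ and the strips $0\le x<d$;
\item at each wall, $W_\delta+Em$ satisfies the hypotheses of
      Proposition~\ref{prop:wall};
\item $K_E<0$ on $O$.
\end{enumerate}
For (b), note that $X(\cdot,E)\to0$ in $C^1$ as $E\to0$, so this curve
eventually lies in the region where $W_\delta=W^\sharp$. Property (c) is
Lemma~\ref{lem:raise}.

\subsection{The potential well}
Take $u$ from Lemma~\ref{lem:bounded}, and take $d$ so small that the strips
lie in $D'$. An orbit segment with both ends over $O$ consists of arcs over
$O$ and of passages through the walls. Diverging variations are preserved on
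the former by (c), and on the latter by Proposition~\ref{prop:wall}(i).
Almost every orbit passes over $O$, by Proposition~\ref{prop:wall}(ii).
Corollary~\ref{cor:cones} now proves Theorem~\ref{thm:well}.

\subsection{The scatterer}
Take $D$ and $u$ from Lemma~\ref{lem:exterior}. The symmetry gives
$z(w+i\ell/2)=-z(w)$, so $m$ has period $\ell/2$. We apply
Proposition~\ref{prop:orbit} with this period, and we extend $V$ evenly into
the hole. Then $V$ is even.

It remains to make $V$ constant far away. For large $\Lambda_0$, the set
$\{u_1>-\Lambda_0\}$ together with $\mathbb C\setminus D$ is a bounded
smooth Jordan domain $\Omega$, because $\partial_tu_1\to-1/3$. Let $\Phi$ be
a smooth convex function that is constant on $(-\infty,-\Lambda_0]$, has
$\Phi'>0$ on $(-\Lambda_0,\infty)$, and equals the identity on
$[2-\Lambda_0,\infty)$. In \eqref{eq:V}, replace $u_1$ by $\Phi(u_1)$. For
large $\Lambda_0$ this changes nothing near the wall, so the same $E_1$ can
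be used. On the annulus $O\cap\Omega$ we have
\[
 \Delta\Phi(u_1)=\Phi'\Delta u_1+\Phi''|\nabla u_1|^2>0,
\]
and hence $K_E<0$ for $E\ge0$. Outside $\Omega$ the potential is a constant
$-e_0$, with $0<e_0\le\frac12e^{4-2\Lambda_0}$.

Place finitely many copies $\Omega_j$ of $\Omega$, with disjoint embedded
closures, in a flat torus, and set $V=-e_0$ between them. Fix
$E\in[0,E_1]$. Let $A_j\subset\Sigma_E$ be the open invariant set of orbits
that pass over the $j$th copy of $O\cap\Omega$. The curvature is nonpositive
outside the walls. By \eqref{eq:JJ}, Proposition~\ref{prop:wall}(i) and
Corollary~\ref{cor:cones}, the flow on each $A_j$ is ergodic and has a
positive exponent.

Almost every straight line in the torus is dense in both directions and, by
Sard's theorem, is nowhere tangent to the curves $\partial\Omega_j$.
Together with Proposition~\ref{prop:wall}(ii), this shows that
$\bigcup_jA_j$ has full measure. Now follow one such line. It visits every
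$\Omega_j$. A segment of the line between consecutive visits, say to
$\Omega_i$ and $\Omega_j$, is part of an orbit that belongs to
$A_i\cap A_j$. This open intersection then has positive measure, so
$A_i=A_j$ up to a null set. Hence $\Sigma_E$ is ergodic and hyperbolic.

The scatterer $V+e_0$ has compact support, and its interval of energies is
$[e_0,e_0+E_1]$. Choose $\Lambda_0$ so large that $1+E_1/e_0\ge E_+/E_-$.
Multiply the potential by $E_-/e_0$, and rescale space so that its support
lies in the open disc of radius $R$. These operations change the orbits only
by a similarity and a constant change of time. This proves
Theorem~\ref{thm:torus}.

\section{Consequences in the full phase space}\label{sec:consequences}

\begin{corollary}[The ergodic hypothesis on an open set]
Consider the open set $\{E_-<H<E_+\}$ in Theorem~\ref{thm:torus}, or
$\{0<H<E_1\}$ in Theorem~\ref{thm:well}. For Lebesgue almost every initial
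condition in this set, the time average of each continuous function equals
its microcanonical average at the energy of the orbit.
\end{corollary}

\begin{proof}
Apply Birkhoff's theorem on each level to a countable dense set of
functions, and then integrate in the energy.
\end{proof}

\begin{corollary}[Two particles]
Let two particles of unit mass move on a flat two-torus containing an
embedded disc of radius $R$, and let them interact through
$V_{\rm sc}(z_1-z_2)$. Their relative motion is ergodic and hyperbolic
whenever the total energy $E$ and the total momentum $P$ satisfy
$E_-\le E-|P|^2/4\le E_+$.
\end{corollary}

\begin{proof}
After a constant change of time, $z_1-z_2$ solves \eqref{eq:newton} with one
scatterer and with energy $E-|P|^2/4$.
\end{proof}

\begin{corollary}[A chaotic component at every energy]
There is $V\in C^\infty(\R^2)$, with $\min V=0$ and $V\to+\infty$ at
infinity, such that for every $E>0$ the level $\Sigma_E$ has a regular
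connected component that is ergodic and hyperbolic.
\end{corollary}

\begin{proof}
Normalize a well from Theorem~\ref{thm:well} so that its minimum is zero and
its interval is $[1,1+\alpha]$. Cutting it off far from $\{V\le1+\alpha\}$
gives a nonnegative $V_1\in C_c^\infty(\R^2)$. For $j\ge0$, place a spatially
rescaled copy of $(1+\alpha)^{-j}V_1$ in a disc of radius $c(j+1)^{-2}$,
choosing these discs disjoint and inside the unit disc. The series converges
in every $C^r$ norm, and its terms cover the energies in $(0,1+\alpha]$.

Add a smooth nondecreasing radial function that vanishes on the unit disc
and, for each $j\ge1$, equals $j\alpha$ on some annulus. A spatially
rescaled copy of $V_1$ in each of these annuli covers the remaining
energies.
\end{proof}

\section{Scope of the argument}\label{sec:scope}

The main external input is Theorem~\ref{thm:cones}. Condition (B3) makes the
first equation for the moving orbit solvable, and the choice of $\lambda$
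does the same for the second. These two steps make the exact correction of
size $O(x^4)$, hence small in the $C^3$ norm required by
Proposition~\ref{prop:wall}. No numerical computation is used.

The conclusions persist under $C^2$-small smooth perturbations supported in
a fixed compact part of the negatively curved region outside the walls. No
stability is claimed for perturbations of the walls themselves. The
potentials are neither central nor real-analytic, and $E_1$ is not
estimated.

Finally, every ergodic component with nonzero exponents of a contact flow is
Bernoulli \cite{Katok}. Each of our flows therefore becomes Bernoulli after
the time change in Corollary~\ref{cor:cones}. We do not prove mixing in the
Newtonian time.

\end{document}
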